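# Rezk completion of the syntax of HoTT and deloopings of compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the 3-sphere has a delooping in homotopy type theory (HoTT), and more generally that every compact Lie group has a classifying type. No axioms are added, and the only higher inductive types used are pushouts and truncations. The usual constructions of classifying spaces involve infinitely many coherence conditions. We avoid them by working in the Rezk completion of the syntax, into which diagrams of classical finite complexes can be imported. There we take a contractible finite complex with a fixed-point-free action, provided by a theorem of Oliver, and replace each orbit by its 2-truncation. The result lifts back to a closed type.

## 1. Introduction

In HoTT, a higher group is given by a delooping: a pointed connected type whose loop type is the underlying type of the group (Buchholtz, van Doorn and Rijke 2018). The spheres $S^0$ and $S^1$ have deloopings in HoTT, namely $\mathbb{RP}^\infty$ and $K(\mathbb Z,2)$. Classically, $S^3$ is the group of unit quaternions, with classifying space $\mathbb{HP}^\infty$. Whether $S^3$ has a delooping in HoTT is a well-known open problem (see Buchholtz 2019). As far as we know, the problem is open for every non-abelian connected compact Lie group.

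The multiplication of $S^3$ was defined by Buchholtz and Rijke (2018). But the bar construction also uses associativity and an infinite tower of higher coherences, which nobody knows how to write in HoTT. For a truncated group the tower can be cut off at a finite stage. This does not help with $S^3$, which is not truncated.

Bocquet (2023) solves a different coherence problem in his proof of homotopy canonicity. He maps the syntax to its *strict Rezk completion*, a weakly equivalent model in which terms form spaces and paths between terms correspond to identifications. The homotopical argument takes place in the completion. Its conclusion is the existence of a closed term, so it lifts back to the syntax.

In this paper we construct types in a similar setting. We do not need a strict model, but we do need to compare the syntax with classical spaces. We therefore use its $\infty$-categorical localization $\overline{\mathcal S}$, which has the following properties:

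- Its objects are the closed types, and each of its morphisms is represented by a closed function.
- It has finite limits, truncations, and finite colimits satisfying descent.
- It receives a functor $c$ from the $\infty$-category of finite complexes. The type $c(Y)$ is built by attaching the cells of $Y$ using pushouts.

A delooping is itself a Rezk completion, that of a groupoid with one object. We obtain it by making one total space contractible, without adding any composition operations, a feature that Bocquet's construction shares. Indeed, if a family over a pointed connected type $B$ has contractible total space, then its fiber is $\Omega B$.

The main idea is that this can be done with finitely many cells. By a theorem of Oliver, the group $K=S^3$ acts without fixed points on a contractible finite complex $X$. For each isotropy group $H$, the classifying space $BH$ is the 2-truncation of the orbit $K/H$, so it is available in HoTT. We glue these truncated orbits in the pattern of $X$ to obtain a type $B$. Descent then shows that the map $1\simeq c(X)\to B$ has fiber $c(K)$.

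**Theorem 1.1.** *Let $G$ be a compact Lie group. There is a closed, pointed, provably connected type $\mathsf BG:\mathcal U_0$ with the following properties.*

1. *There is a closed equivalence $c(G)\simeq\Omega\mathsf BG$ taking multiplication to concatenation. It respects all higher coherences: in $\overline{\mathcal S}$, the Čech nerve of $1\to\mathsf BG$ is $c$ applied to the bar construction $G^\bullet$.*
2. *Every finite $G$-CW complex $V$ is represented by a closed family $\mathsf BG\to\mathcal U_0$. Its fiber is $c(V)$, and the Čech nerve of the fiber inclusion is $c$ applied to the action groupoid $G^\bullet\times V$.*
3. *Every continuous homomorphism $\varphi:G\to G'$ of compact Lie groups has a delooping: a closed pointed map $\mathsf BG\to\mathsf BG'$ inducing $c(\varphi^\bullet)$ on Čech nerves.*
4. *Every functor from $\overline{\mathcal S}$ to an $\infty$-topos that preserves finite limits, finite colimits and surjections sends $\mathsf BG$ to the constant object on the classifying space of $G$.*

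In particular, HoTT proves that $S^3$ has a delooping. It also defines $BO(n)$, $BU(n)$ and $BSp(n)$ with their universal sphere bundles, for each numeral $n$.

The theorem is proved in a classical metatheory, separately for each $G$. It asserts the existence of derivations in HoTT, which use neither excluded middle, choice nor Whitehead's principle. We do not write these derivations out, and nothing here has been formalized.

### Related work

Eilenberg–MacLane spaces were constructed in HoTT by Licata and Finster (2014), and real projective spaces by Buchholtz and Rijke (2017). Buchholtz, Christensen, Flaten and Rijke (2025) deloop the central H-spaces, a class that does not contain $S^3$. Extensions of HoTT with strict equality or with cohesion offer other routes to classifying spaces, whereas our result concerns the unextended theory.

Spaces of closed terms were also used by Sattler and Kapulkin (2019) to prove homotopy canonicity. For the localization of the syntax we rely on Kapulkin (2017), Kapulkin and Szumiło (2017) and Cisinski (2019).

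Decomposing $BG$ into classifying spaces of subgroups is a classical technique. Dwyer, Miller and Wilkerson (1987) use it for $BS^3$, and Jackowski, McClure and Oliver (1992) obtain such decompositions from actions on mod $p$ acyclic complexes. We need a finite and integral decomposition, which comes from Oliver (1976). Our contribution is to show that it can be carried out in HoTT.

### Outline

Section 2 collects the results that we cite. Section 3 describes the Rezk completion of the syntax, and Section 4 imports finite complexes into it. Section 5 deloops the 3-sphere, a case that already contains the main construction. Section 6 treats arbitrary compact Lie groups and proves Theorem 1.1.

## 2. Background

### 2.1. Type theory

By HoTT we mean the theory of the HoTT book (Univalent Foundations Program 2013), with univalent universes $\mathcal U_n$ closed under pushouts and truncations. We use the following theorems of HoTT.

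- **(T1) Descent** (Rijke 2018, Chapter 2). View a commuting cube as a map from an upper square to a lower square. Suppose that the lower square is a pushout, and that the two side faces over its span are pullbacks. Then the upper square is a pushout if and only if the other two side faces are pullbacks.
- **(T2)** The circle is a 1-type (Licata and Shulman 2013). Finite sums and products of 1-types are 1-types. The 1-types of a universe form a 2-type.
- **(T3)** The $n$-connected and $n$-truncated maps form a pullback-stable orthogonal factorization system. The sphere $S^k$ is $(k-1)$-connected. A pointed type $A$ is $n$-connected if and only if $1\to A$ is $(n-1)$-connected.
- **(T4)** Base change along a surjection reflects equivalences.

The next lemma is an instance of modal descent (Cherubini and Rijke 2021).

**Lemma 2.1** (in HoTT). *Consider a commuting square*
$$\begin{array}{ccc}A&\longrightarrow&A'\\ {\scriptstyle f}\downarrow&&\downarrow\\ B&\longrightarrow&B'\end{array}$$
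*whose horizontal maps are 2-connected, and in which $A'$ and $B'$ are 2-types. If the fibers of $f$ are 1-types, then the square is a pullback.*

*Proof.* The family of fibers of $f$ is a map from $B$ to the 2-type of 1-types, so it extends along $B\to B'$. Let $E$ be the total space of the extension. It is a 2-type, and $A\to E$ is a pullback of $B\to B'$, hence 2-connected.

Thus $A\to E\to B'$ and $A\to A'\to B'$ both factor $A\to B'$ as a 2-connected map followed by a 2-truncated map. By (T3), the two factorizations are equivalent. ∎

### 2.2. Finite presheaves

For a small $\infty$-category $\mathcal A$, let $\mathcal P^{\mathrm{fin}}(\mathcal A)$ be the smallest full subcategory of presheaves of spaces that contains $\emptyset$ and the representables and is closed under pushouts. If $\mathcal C$ has finite colimits, then restriction identifies finite-colimit-preserving functors $\mathcal P^{\mathrm{fin}}(\mathcal A)\to\mathcal C$ with arbitrary functors $\mathcal A\to\mathcal C$ (Lurie 2009, §5.3.6).

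When $\mathcal A$ is a point, we obtain the $\infty$-category $\mathsf{Fin}$ of **finite spaces**, those with the homotopy type of a finite CW complex.

A natural transformation is **cartesian** if all its naturality squares are pullbacks.

### 2.3. Transformation groups

Subgroups are always closed. Every compact Lie group embeds in some $SU(m)$, and every simply connected compact Lie group is 2-connected. By Elmendorf (1983), the $\infty$-category of $G$-CW complexes is that of presheaves on the orbit category of $G$. We write $|Y|$ for the underlying space of a $G$-space $Y$, and call $Y$ contractible when $|Y|$ is.

**Theorem 2.2** (Illman 1983). *A compact smooth $G$-manifold, with or without boundary, is a finite $G$-CW complex.*

**Theorem 2.3** (Oliver 1976). *If the identity component of a compact Lie group $G$ is non-abelian, then $G$ acts smoothly on some closed disk without fixed points.*

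## 3. The Rezk completion of the syntax

Let $\mathcal S$ be the category of contexts of HoTT. We regard a closed type as a context of length one. The display maps and the provable equivalences make $\mathcal S$ a fibration category (Avigad, Kapulkin and Lumsdaine 2015).

**Definition 3.1.** The **Rezk completion of the syntax** is the $\infty$-categorical localization $i:\mathcal S\to\overline{\mathcal S}$ at the provable equivalences.

We usually omit $i$ from the notation. The following facts are known (Cisinski 2019, §§7.5–7.6; Kapulkin and Szumiło 2017; Kapulkin 2017).

**Proposition 3.2.**

1. *$\overline{\mathcal S}$ has finite limits. The functor $i$ preserves the terminal object and pullbacks along fibrations.*
2. *Every object is equivalent to a closed type. Homotopy classes of morphisms between closed types are closed functions up to identification.*
3. *Every diagram in $\overline{\mathcal S}$ indexed by a finite poset is equivalent to a judgmentally commuting diagram of closed types.*
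4. *$\overline{\mathcal S}$ is locally cartesian closed, and function types are exponentials.*

The references give (3) with contexts in place of closed types. We then pack each context into an iterated $\Sigma$-type. This preserves judgmental commutativity, because packing followed by unpacking is judgmentally the identity.

By (1), the space of paths between closed terms $x,y$ in $\mathrm{Map}(1,A)$ is $\mathrm{Map}(1,x=y)$. This is Bocquet's completeness condition. Property (2) plays the role of his weak lifting of terms.

**Lemma 3.3.** *A judgmentally commuting square of closed types is a pullback in $\overline{\mathcal S}$ if and only if it is provably a homotopy pullback. The same holds for pushouts.*

*Proof.* For pullbacks, replace one leg by its mapping path fibration. The strict pullback is then the type-theoretic homotopy pullback, and $i$ preserves it. By Proposition 3.2(2), the comparison map is invertible in $\overline{\mathcal S}$ exactly when it is provably an equivalence.

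For pushouts, we first note that the equivalence
$$\mathrm{Map}(W,Y^A)\simeq\mathrm{Map}(W\times A,Y)$$
is coherently natural in the closed type $A$. Indeed, $\mathrm{Map}(i-,iZ)$ is universal among presheaves of spaces under $\mathcal S(-,Z)$ that invert equivalences. The displayed map is therefore induced by the corresponding natural bijection of hom-sets of $\mathcal S$.

Let $D$ be the square. If $D$ is provably a pushout, then $Y^D$ is provably a pullback for every closed $Y$. Applying $\mathrm{Map}(1,-)$ shows that $D$ is a pushout in $\overline{\mathcal S}$.

Conversely, let $D$ be a pushout in $\overline{\mathcal S}$. So is $W\times D$ for every $W$. Hence $Y^D$ is a pullback in $\overline{\mathcal S}$, and so provably a pullback. The map from the type-theoretic pushout to the last corner of $D$ thus induces an equivalence on function types into every closed $Y$. It is therefore invertible up to homotopy. ∎

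We call an object or morphism of $\overline{\mathcal S}$ connected, truncated or surjective if a representative is provably so. An object is **small** if it is equivalent to a closed type in $\mathcal U_0$.

**Proposition 3.4.** *The $\infty$-category $\overline{\mathcal S}$ has finite colimits, which are stable under base change. Its 2-truncated objects form a reflective subcategory, with reflector $\tau$ and unit $\eta$ given by $\|-\|_2$. Small objects are closed under finite colimits and $\tau$. The statements (T1)–(T4) and Lemma 2.1 hold in $\overline{\mathcal S}$.*

*Proof.* The empty type is initial, since $Y^0$ is contractible.

Represent a span by closed functions $B\xleftarrow{f}A\xrightarrow{g}C$, and let $P$ be its type-theoretic pushout. Put
$$C'\triangleq(p:P)\times(z:C)\times(p=\mathsf{inr}\,z).$$
Map $A$ to $C'$ by $a\mapsto(\mathsf{inl}(fa),ga,\mathsf{glue}\,a)$. The projection $C'\to C$ is an equivalence under $A$. The square formed by $A$, $B$, $C'$ and $P$ commutes judgmentally and is provably a pushout. By Lemma 3.3, it is a pushout in $\overline{\mathcal S}$. Stability under base change follows from local cartesian closure.

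For a closed 2-type $Y$, the map $Y^{\|A\|_2}\to Y^A$ is an equivalence. Taking global points shows that $A\to\|A\|_2$ is a reflection. These reflections assemble into $\tau$ and $\eta$. The claim about small objects follows from the closure properties of $\mathcal U_0$.

The remaining statements concern diagrams indexed by finite posets. We represent such a diagram by Proposition 3.2(3), apply the theorem of HoTT, and translate using Lemma 3.3. ∎

## 4. Finite complexes in the syntax

**Construction 4.1.** Let $c:\mathsf{Fin}\to\overline{\mathcal S}$ be the finite-colimit-preserving functor that sends the point to $1$. Its values are small, and $c(S^n)$ is the usual type $S^n$.

The functor $c$ need not preserve pullbacks, but it preserves those that we need. This follows from a general form of descent, which we use again in Section 5.

**Lemma 4.2.** *Let $\alpha:F\to F'$ be a natural transformation between finite-colimit-preserving functors $\mathcal P^{\mathrm{fin}}(\mathcal A)\to\overline{\mathcal S}$. If its restriction to $\mathcal A$ is cartesian, then $\alpha$ is cartesian.*

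*Proof.* Call a morphism *good* if its naturality square is a pullback. Call an object $Y$ *good* if every morphism from a representable to $Y$ is good.

If $Y$ is good, then every morphism $Z\to Y$ is good. This follows by induction on $Z$, because base change along $\alpha_Y$ preserves the initial object and pushouts.

It remains to show, by induction, that every object is good. Representables are good by hypothesis, and $\emptyset$ is good vacuously.

Let $Y=Y_1\sqcup_{Y_0}Y_2$ with each $Y_j$ good. By the previous paragraph, the maps $Y_0\to Y_1$ and $Y_0\to Y_2$ are good. By (T1), so are $Y_1\to Y$ and $Y_2\to Y$. Colimits of presheaves are pointwise, so any map from a representable to $Y$ factors through $Y_1$ or $Y_2$. It is then a composite of good morphisms, hence good. ∎

**Lemma 4.3.** *Let $Y'\to Y$ be a map of finite spaces with finite homotopy fibers. For every finite space $Z$ over $Y$, the pullback $Z\times_YY'$ is finite and is preserved by $c$. In particular, $c$ preserves finite products.*

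*Proof.* Regard $Y$ as an $\infty$-groupoid, so that $\mathcal P^{\mathrm{fin}}(Y)$ is the $\infty$-category of finite spaces over $Y$. The functor $Z\mapsto Z\times_YY'$ preserves colimits and sends points to finite spaces, so it lands in $\mathsf{Fin}$.

Apply Lemma 4.2 to the transformation $c(Z\times_YY')\to c(Z)$. The hypothesis holds because every morphism of $Y$ is invertible. ∎

**Lemma 4.4.** *Let $n\in\{0,2\}$. If a finite space $Y$ is $n$-connected, then so is $c(Y)$.*

*Proof.* Up to homotopy, $Y$ is obtained from a point by attaching finitely many cells of dimensions $k>n$. For $n=0$, collapse a maximal tree. For $n=2$, use a minimal cell structure (Hatcher 2002, Proposition 4C.1).

Each attachment becomes a pushout of $S^{k-1}\to1$, which is $(n-1)$-connected. By (T3), the composite $1\to c(Y)$ is $(n-1)$-connected, so $c(Y)$ is $n$-connected. ∎

**Lemma 4.5.** *Let $f:Y'\to Y$ be a map of finite spaces. Suppose that $Y$ is connected and that the homotopy fiber of $f$ is a finite disjoint union of tori. Then the naturality square of $\eta$ at $c(f)$ is a pullback.*

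*Proof.* By Lemma 4.3, the fiber of $c(f)$ over a point coming from $Y$ is a finite sum of finite products of circles. It is a 1-type by (T2). Since $c(Y)$ is connected and being a 1-type is a proposition, all fibers of $c(f)$ are 1-types. Lemma 2.1 applies. ∎

## 5. Delooping the 3-sphere

**Definition 5.1.** A compact Lie group is **toral** if its identity component is a torus, possibly trivial. A **toral $G$-complex** is a finite $G$-CW complex whose isotropy groups are toral.

Subgroups, quotients and finite products of toral groups are toral. Let $\mathcal O_G$ be the $\infty$-category of orbits $G/H$ with $H$ toral. By Elmendorf's theorem, the toral $G$-complexes form the $\infty$-category $\mathcal P^{\mathrm{fin}}(\mathcal O_G)$. Orbits are closed manifolds, so $|{-}|$ is a finite-colimit-preserving functor $\mathcal P^{\mathrm{fin}}(\mathcal O_G)\to\mathsf{Fin}$.

For the rest of this section, fix a connected and simply connected compact Lie group $K$.

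**Construction 5.2.** Consider the functor from $\mathcal O_K$ to the arrow category of $\overline{\mathcal S}$ given by
$$K/H\ \longmapsto\ \bigl(\eta:c|K/H|\to\tau c|K/H|\bigr).$$
It extends to a finite-colimit-preserving functor on toral $K$-complexes. The domain of the extended arrow is $c|{-}|$, since both preserve finite colimits and they agree on orbits. We write the extension as
$$\alpha_Y:c|Y|\longrightarrow Q(Y).$$
Thus $Q$ preserves finite colimits and has small values. Informally, $Q(Y)$ is $Y$ with each orbit replaced by its 2-truncation.

**Proposition 5.3.** *The transformation $\alpha$ is cartesian, and each $\alpha_Y$ is surjective.*

*Proof.* By Lemma 4.2, it suffices to check cartesianness on maps of orbits. Up to isomorphism, such a map is a projection $K/H\to K/H'$ with $H\subseteq H'$ toral. It is a fiber bundle with connected base and fiber $H'/H$.

The identity component of $H'$ is a torus, and it acts transitively on each of the finitely many components of $H'/H$. Each component is thus a quotient of a torus by a closed subgroup, hence a torus. So Lemma 4.5 applies.

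The maps $\eta$ are surjective, and surjections are closed under finite colimits in the arrow category. ∎

**Lemma 5.4.** *The object $Q(K/1)$ is terminal. On finite free $K$-complexes, there is an essentially unique natural transformation $Q(N)\to c(N/K)$, and it is an equivalence.*

*Proof.* Since $K$ is 2-connected, $Q(K/1)=\tau c(K)$ is terminal by Lemma 4.4.

The finite free complexes form $\mathcal P^{\mathrm{fin}}(\mathcal A)$, where $\mathcal A\subseteq\mathcal O_K$ is the full subcategory on $K/1$. Both functors preserve finite colimits, and both restrict to the terminal functor $\mathcal A\to\overline{\mathcal S}$. ∎

**Theorem 5.5.** *There is a closed pointed type $B:\mathcal U_0$ for which HoTT proves that $B$ is connected and that $\Omega B\simeq S^3$.*

*Proof.* Take $K=SU(2)$. Every proper subgroup of $K$ has dimension at most 1, and is therefore toral. By Theorems 2.3 and 2.2, there is a contractible toral $K$-complex $X$.

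Put $B\triangleq Q(X)$. Since $c|X|\simeq1$, the map $\alpha_X$ is a point of $B$. It is surjective, so $B$ is connected.

Choose a $K$-map $K/1\to X$. By Proposition 5.3 and Lemma 5.4, we have a pullback square
$$\begin{array}{ccc}c(K)&\longrightarrow&c|X|\simeq1\\ \downarrow&&\downarrow\\ 1\simeq Q(K/1)&\longrightarrow&B.\end{array}$$
The two points of $B$ in this square are homotopic, since $c(K)$ has a point. Hence $S^3\simeq c(K)\simeq\Omega B$ in $\overline{\mathcal S}$.

The object $B$ is small. By Proposition 3.2(2), it is represented by a closed type in $\mathcal U_0$, and the equivalence is represented by a closed term. ∎

**Corollary 5.6.** *HoTT defines a family $\mathbb{HP}^{(-)}:\mathbb N\to\mathcal U_0$ with $\mathbb{HP}^0=1$, in which $\mathbb{HP}^{n+1}$ is the mapping cone of a map $S^{4n+3}\to\mathbb{HP}^n$. The sequential colimit of this family is $B$.*

*Proof.* Work in HoTT. Let $\mathbb{HP}^n\to B$ be the $(n+1)$-fold fiberwise join of $1\to B$ (Rijke 2017). Its fiber is the $(n+1)$-fold join of $S^3$, which is $S^{4n+3}$. By the definition of the join, the next stage is the mapping cone of the inclusion of this fiber. By the same reference, the colimit is the image of $1\to B$, which is $B$. ∎

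## 6. Classifying types of compact Lie groups

Two things remain. In general the isotropy groups of Oliver's action are not toral, and we have not yet identified the group structure on the loop type.

### 6.1. Contractible toral complexes

Throughout this subsection, pushouts and factorizations are taken in the $\infty$-category of $G$-spaces.

**Lemma 6.1.** *The product of a toral $G$-complex and a finite $G$-CW complex is equivalent to a toral $G$-complex.*

*Proof.* Products distribute over colimits, so it suffices to consider $G/H\times G/L$ with $H$ toral. This is a closed $G$-manifold whose isotropy groups are subconjugate to $H$. Theorem 2.2 applies. ∎

**Definition 6.2.** A $G$-space $Y$ is **tame** if every map $Z\to Y$ from a toral complex factors as $Z\to Z'\to Y$, where $Z'$ is a toral complex and $|Z'|\to|Y|$ is an equivalence.

**Lemma 6.3.** *If there is a contractible toral $H$-complex $E$, then $G/H$ is tame.*

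*Proof.* The functor $G\times_H-$ is an equivalence from $H$-spaces to $G$-spaces over $G/H$, and it matches $H/L$ with $G/L$. So a toral complex over $G/H$ has the form $G\times_HZ$ for a toral $H$-complex $Z$.

The join $Z*E$ is the pushout of $Z\leftarrow Z\times E\to E$. It is contractible, and it is a toral complex by Lemma 6.1. The required factorization passes through $G\times_H(Z*E)$. ∎

**Lemma 6.4.** *Tame $G$-spaces are closed under pushouts.*

*Proof.* Let $Y=Y_1\sqcup_{Y_0}Y_2$ with each $Y_j$ tame. Tameness depends only on the restriction of a $G$-space to $\mathcal O_G$, and this restriction preserves pushouts. We may therefore assume that the $Y_j$ are possibly infinite $G$-CW complexes with toral isotropy groups. We may also assume that the maps are cellular and that $Y$ is their double mapping cylinder.

By compactness, a map $Z\to Y$ from a toral complex lands in $Z_1\sqcup_{Z_0}Z_2$, for finite subcomplexes $Z_j\subseteq Y_j$. Factor $Z_0\to Y_0$ through some $Z_0'$, using the tameness of $Y_0$. For $j=1,2$, factor the induced map $Z_j\sqcup_{Z_0}Z_0'\to Y_j$ through some $Z_j'$, using the tameness of $Y_j$.

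Then $Z\to Y$ factors through the toral complex $Z'=Z_1'\sqcup_{Z_0'}Z_2'$. The map $|Z'|\to|Y|$ is a pushout of three equivalences, so it is an equivalence. ∎

**Proposition 6.5.** *Every compact Lie group $G$ has a contractible toral $G$-complex.*

*Proof.* We use lexicographic induction on the dimension and the number of components of $G$. If $G$ is toral, a point will do.

Otherwise, Theorems 2.3 and 2.2 give a contractible finite $G$-CW complex $D$ whose isotropy groups are proper subgroups. Its orbits are tame, by the induction hypothesis and Lemma 6.3. The empty $G$-space is tame, and $D$ is built from it and these orbits by pushouts. So $D$ is tame by Lemma 6.4. Factoring $\emptyset\to D$ gives the required complex. ∎

### 6.2. Homotopy quotients

Let $G$ be a compact Lie group. Choose an embedding of $G$ in a connected and simply connected compact Lie group $K$. Choose also a contractible toral $K$-complex $X$. We use $Q$ and $\alpha$ from Construction 5.2.

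**Construction 6.6.** For a finite $G$-CW complex $V$, the induced space $K\times_GV$ is a finite $K$-CW complex. By Lemma 6.1, we can define
$$V/\!\!/G\triangleq Q\bigl(X\times(K\times_GV)\bigr),\qquad \mathsf BG\triangleq\mathrm{pt}/\!\!/G=Q(X\times K/G).$$

**Lemma 6.7.** *If $c|{-}|$ sends a square of toral $K$-complexes to a pullback, then so does $Q$.*

*Proof.* Let $Y$ be the last corner of the square. By Proposition 5.3, base change along $\alpha_Y$ takes the image of the square under $Q$ to its image under $c|{-}|$. This base change preserves pullbacks. It also reflects equivalences, since $\alpha_Y$ is surjective. ∎

**Proposition 6.8.** *There is a map $c|V|\to V/\!\!/G$, natural in $V$, whose Čech nerve is $c(G^\bullet\times V)$. The square*
$$\begin{array}{ccc}c|V|&\longrightarrow&V/\!\!/G\\ \downarrow&&\downarrow\\ 1&\longrightarrow&\mathsf BG\end{array}$$
*is a pullback, and $\mathsf BG$ is connected.*

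*Proof.* Put $W=K\times_GV$. Let $N_\bullet$ be the Čech nerve of the principal $G$-bundle $K\times V\to W$. Then $N_n\cong K\times G^n\times V$ is equivalent to a finite free $K$-complex, and $N_\bullet/K$ is the action groupoid $G^\bullet\times V$.

The projection $X\times W\to W$ is an equivalence on underlying spaces. It therefore induces an equivalence on spaces of maps out of any free complex. Hence the augmentation of $N_\bullet$ lifts essentially uniquely, and naturally in $V$, to
$$N_\bullet\to X\times W.$$
Applying $Q$ and Lemma 5.4 gives an augmented simplicial object $c(G^\bullet\times V)\to V/\!\!/G$.

We check that it is a Čech nerve. For $n\ge1$, consider the square over $X\times W$ formed by the maps $N_n\to N_{n-1}$ and $N_n\to N_0$, which respectively omit and select the last vertex. On underlying spaces it is a base change of $K\times V\to W$, a map with finite fiber $G$. By Lemmas 4.3 and 6.7, $Q$ sends it to a pullback. By induction on $n$, the object $Q(N_n)$ is the $(n+1)$-fold fiber power of $Q(N_0)$ over $V/\!\!/G$, as required.

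The square in the statement is the image under $Q$ of a square whose underlying spaces are
$$\begin{array}{ccc}K\times V&\longrightarrow&K\times_GV\\ \downarrow&&\downarrow\\ K&\longrightarrow&K/G.\end{array}$$
This is a base change of a map with finite fiber $|V|$, so the same two lemmas apply.

Finally, $c(K/G)$ is connected by Lemma 4.4, and it surjects onto $\mathsf BG$ by Proposition 5.3. ∎

### 6.3. Homomorphisms

**Proposition 6.9.** *Let $\varphi:G\to G'$ be a continuous homomorphism. Let $\mathsf BG$ and $\mathsf BG'$ be built from choices $(K,X)$ and $(K',X')$. Then there is a pointed map $\mathsf BG\to\mathsf BG'$ inducing $c(\varphi^\bullet)$ on Čech nerves. In particular, $\mathsf BG$ is independent of the choices, up to pointed equivalence.*

*Proof.* Suppose first that $\varphi$ extends to a homomorphism $p:K\to K'$, and that there is a $p$-equivariant map $X\to X'$.

The functor $p_!=K'\times_K-$ sends $K/H$ to $K'/p(H)$, so it preserves toral complexes. The maps $K/H\to K'/p(H)$ induce a transformation $Q\to Q'p_!$ on orbits, and hence on all toral complexes. On a free complex $N$, it is the canonical identification of $c(N/K)$ with $c((p_!N)/K')$, by the uniqueness in Lemma 5.4.

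Let $N_\bullet$ and $N'_\bullet$ be as in the proof of Proposition 6.8, with $V$ a point. We have evident maps
$$p_!N_\bullet\to N'_\bullet,\qquad p_!(X\times K/G)\to X'\times K'/G'.$$
They commute with the augmentations after projecting to $K'/G'$. Since $p_!N_\bullet$ is free and $X'$ is contractible, they also commute before projecting. Applying $Q'$ and composing with $Q\to Q'p_!$ gives the required map.

If $\varphi$ is the identity, this map is an equivalence, being a pointed map between connected types that is an equivalence on loop types.

In general, embed $G$ in $K\times K'$ by the graph of $\varphi$, and use the contractible toral complex $X\times X'$. This gives a third classifying type $B''$. Applying the first case to the two projections yields $\mathsf BG\leftarrow B''\to\mathsf BG'$. The left map lies over the identity of $G$, so it is an equivalence. ∎

### 6.4. Proof of the main theorem

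*Proof of Theorem 1.1.* We use the object $\mathsf BG$ of Construction 6.6, which exists by Proposition 6.5. It is small, and by Proposition 6.8 it is pointed and connected. By Proposition 3.2(2), it is represented by a closed pointed type in $\mathcal U_0$, and all the maps and homotopies below are represented by closed terms.

For (1), take $V$ to be a point in Proposition 6.8. In degree 1, the equivalence of simplicial objects is $c(G)\simeq\Omega\mathsf BG$. In degree 2, its compatibility with the face maps identifies multiplication with concatenation.

For (2), take the family of fibers of $V/\!\!/G\to\mathsf BG$ and use Proposition 6.8. Part (3) is Proposition 6.9.

For (4), let $F$ be such a functor, and let $\Delta$ be the constant-object functor of the $\infty$-topos. Then $Fc\simeq\Delta$ on finite spaces, because both preserve finite colimits and the point. So $1\to F(\mathsf BG)$ is an effective epimorphism with Čech nerve $\Delta(G^\bullet)$. Its codomain is the colimit of this nerve, which is $\Delta$ of the classifying space of $G$. ∎

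## 7. Future work

Our construction takes the group as an external parameter. It gives a closed type $\mathsf BU(n)$ for each numeral $n$, but not a single closed family indexed by $n:\mathbb N$. Such a family would require a description of the complexes of Proposition 6.5 that is uniform inside the theory, and we do not know whether one exists.

For $S^3$, it should be feasible to turn the proof into an explicit term. One would fix a cell structure on a fixed-point-free contractible $SO(3)$-complex and write down its finitely many attaching maps between truncated orbits. This would allow the delooping to be used in a proof assistant.

Finally, the proof relies on a geometric group action. It therefore does not cover finite loop spaces that are not Lie groups, and it would be interesting to know which of those have classifying types in HoTT.
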